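\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\title{Porous Medium Equation: Instability of Radial Focusing and Closing of Elongated Holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the focusing (hole-filling) problem for
\begin{equation*}
\partial_t\rho=\Delta\rho^m,\quad (x,t)\in\mathbb{R}^n\times\mathbb{R}_+,\quad n\geq2,\quad m>1.
\end{equation*}
Radial holes close like the self-similar solution of Aronson and Graveleau. Experiments, computations and formal expansions from 1998--2001 indicate that an arbitrarily small elongation destroys this regime, and that an elongated hole closes like an eye. We prove both statements for all $m>1$ and $n\geq2$, for even, axially symmetric data satisfying two monotonicity conditions. Planar elliptic holes of any positive eccentricity are included. At the closing time $T$ the pressure grows linearly from the closing point, and its blow-up is a pair of colliding plane waves. The minor and major semi-axes of the hole are asymptotic to $c_*(T-t)$ and $\sqrt{2c_*(T-t)/k_*}$ for some $c_*,k_*>0$, and the rescaled hole converges to the region between two paraboloids. The proof rests on an anisotropic scaling which is not a symmetry of the equation but produces a sub-solution.
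\end{abstract}

\noindent 2020 {\bf MSC.} 35B35; 35B40; 35B51; 35K65; 35R35; 76S05.

\tableofcontents

\section{Introduction}
The porous medium equation describes the flow of a gas through a porous solid, the spreading of viscous gravity currents and the dispersal of crowded populations; see~\cite{V}. This article concerns its Cauchy problem
\begin{equation}\label{de}
\begin{cases}
\partial_t\rho=\Delta\rho^m,&(x,t)\in\mathbb{R}^n\times\mathbb{R}_+,\ n\geq2,\\
\rho(x,0)=\rho_0(x)\geq0,&x\in\mathbb{R}^n,
\end{cases}
\end{equation}
with $m>1$. The pressure $P:=\frac{m}{m-1}\rho^{m-1}$ solves
\begin{equation}\label{pe}
\partial_tP=(m-1)P\Delta P+|\nabla P|^2.
\end{equation}
The speed of propagation is finite, so a hole in the support of $\rho_0$ persists for a while and is filled at a finite time $T$. The \emph{focusing problem} asks how the hole disappears. Our purpose is to answer this question for elongated holes.

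The regularity theory for~\eqref{de} does not reach this event. For compactly supported data, the pressure is Lipschitz continuous and the free boundary is $C^{1,\alpha}$ once the support has covered a ball containing the initial support~\cite{CVW,CW}. He~\cite{He} extended these results to equations with a logistic source. The free boundary is smooth where the solution is flat~\cite{KKV} and, by the recent work~\cite{LWZ}, at points outside the initial support near which the solution is monotone in a cone of directions. None of these hypotheses holds at the point where a hole closes.

Radial focusing is well understood. Aronson and Graveleau~\cite{AG} constructed self-similar solutions of the second kind, with
\begin{equation}\label{AGsol}
\{P(\cdot,t)=0\}=\{|x|\leq C(T-t)^{1/\alpha}\},\qquad P(x,T)=c|x|^{2-\alpha},\qquad \alpha=\alpha(m,n)\in(1,2).
\end{equation}
Angenent and Aronson~\cite{AA95} proved that they describe the closing of radial holes to leading order. The dependence of $\alpha$ on $m$ was studied in~\cite{AGV}.

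Much less is known without radial symmetry. Angenent and Aronson~\cite{AA01} proved that non-radial self-similar solutions with large wave numbers bifurcate from~\eqref{AGsol}. They also treated the eikonal equation, which is~\eqref{pe} with $m=1$~\cite{AA03}. Denzler and McCann~\cite{DM} found explicit non-radial solutions with quadratic pressure. As noted in~\cite[Section 1]{BAA}, the bifurcation theory gives no information on the simplest perturbation, namely elongation (wave number two). The experiments of Diez et al.~\cite{Diez} and the computations of Betel\'u, Aronson and Angenent~\cite{BAA} led to the following prediction.
\begin{itemize}
\item[(A)] \emph{For every $m>1$, radial focusing is unstable under elongation of the hole.}
\end{itemize}
Angenent, Aronson, Betel\'u and Lowengrub~\cite{AABL} then studied elongated planar holes with two axes of symmetry. Their adaptive computations and formal asymptotics gave a second prediction.
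\begin{itemize}
\item[(B)] \emph{The minor and major axes are of order $T-t$ and $\sqrt{T-t}$, and the rescaled hole tends to an eye bounded by two parabolic arcs.}
\end{itemize}
We know of no proof of either statement for any $m>1$.

There are two difficulties. The solutions~\eqref{AGsol} are not explicit. Moreover, a slightly elongated hole has to be followed through arbitrarily many scales, during which it is close neither to~\eqref{AGsol} nor to its final shape.

We use the idea behind the Lipschitz estimate of He~\cite[Section 4]{He}. The equation considered there has no scaling invariance, but a suitable dilation still turns solutions into sub-solutions. Its derivative at the identity, combined with monotonicity and the Aronson--B\'enilan estimate, controls the pressure. Here we apply a volume-preserving dilation to the potential $w=\int_0^t\rho^m$. Writing $y=x_n$, the derivative of this dilation is $x_1w_y+yw_{x_1}$. Up to a controlled error it is a sub-solution of the linearized equation in the quadrant $\{x_1,y>0\}$. The derivative of a rotation, $x_1w_y-yw_{x_1}$, is an exact solution there, and it is positive when the hole is elongated. Comparing the two shows that the elongation never fades. The amount by which the dilation fails to be a symmetry then forces the elongation to grow at a power rate.

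With this estimate and the Aronson--B\'enilan inequality we prove that the pressure grows linearly from the closing point, which gives (A). We then show that the speed and the curvature of the two approaching fronts have positive limits, which gives (B). To carry inequalities up to the free boundary we adapt Caffarelli's non-degeneracy argument for the obstacle problem~\cite{C}. The iteration in Section~\ref{shape} is in the spirit of~\cite{CW} and of the proof of the boundary Harnack principle in~\cite{DS}.

\begin{definition}[Weak solution]
Let $\rho_0\geq0$ be bounded and continuous. A weak solution of~\eqref{de} is a bounded continuous function $\rho\geq0$ on $\mathbb{R}^n\times[0,\infty)$ which equals $\rho_0$ at $t=0$ and satisfies the equation in the sense of distributions.
\end{definition}

Besides linear elliptic and parabolic theory, we use three classical facts.
\begin{itemize}
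\item[(F1)] The weak solution exists, is unique, propagates with finite speed and is smooth where it is positive for $t>0$. It is the locally uniform limit of the smooth positive solutions with data $e^{\epsilon\Delta}\rho_0+\epsilon$. If $\rho_0\not\equiv0$, it eventually becomes positive at each point~\cite{V}.
\item[(F2)] The Aronson--B\'enilan estimate $\Delta P\geq-1/((m-1)t)$ holds~\cite{AB}. Hence $P_t\geq|\nabla P|^2-P/t$, and $tP$ is non-decreasing in $t$.
\item[(F3)] A bounded non-negative local solution in $B_1\times(-1,0]$ satisfies a H\"older estimate in $B_{1/2}\times[-\frac12,0]$, with constants depending only on $m$, $n$ and its supremum~\cite{DF}.
\end{itemize}
Throughout, $B_R(x_0)$ is an open ball, $B_R:=B_R(0)$, and
\begin{equation*}
x=(x',y)\in\mathbb{R}^{n-1}\times\mathbb{R},\qquad \xi:=|x'|,\qquad r:=|x|.
\end{equation*}
Positive constants $c,C$ may depend on $m$, $n$ and $\rho_0$.

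\medskip
\noindent\emph{Organization of this paper.} Section~\ref{mr} states the results. Section~\ref{flat} derives the flattening estimate from the anisotropic scaling. Section~\ref{growth} proves the linear growth of the pressure, and Section~\ref{shape} identifies the shape of the hole. Two standard lemmas are proved in the Appendix.

\section{Main results}\label{mr}
We assume that $\rho_0\geq0$ is bounded, continuous and depends only on $(\xi,|y|)$. For $n=2$ this is symmetry in both axes. We further assume that
\begin{align}
&\{\rho_0=0\}\text{ is a bounded neighbourhood of the origin},\label{i1}\\
&\rho_0\text{ is non-decreasing in }\xi\text{ for fixed }y,\label{i2}\\
&\rho_0\text{ is non-decreasing in }|y|\text{ on each sphere }\partial B_R,\text{ and }\rho_0\text{ is not radial}.\label{i3}
\end{align}
Condition~\eqref{i3} says that the data are elongated in the $x'$ directions, by an amount that may be arbitrarily small. The hole, the arrival time and the closing time are
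\begin{equation*}
H(t):=\{x:\rho(x,t)=0\},\qquad \mathcal T(x):=\inf\{t\geq0:\rho(x,t)>0\},\qquad T:=\mathcal T(0)\in(0,\infty).
\end{equation*}

The first theorem shows that the singularity~\eqref{AGsol} does not form.

\begin{theorem}[Sharp growth at the closing point]\label{t1}
Let $m>1$, $n\geq2$, and assume~\eqref{i1}--\eqref{i3}. There is $C>0$ such that
\begin{equation*}
P(x,t)\leq C|x|\quad\text{in }\mathbb{R}^n\times[T/2,T],\qquad\text{and}\qquad P(ye_n,T)\geq C^{-1}|y|\quad\text{for small }|y|.
\end{equation*}
\end{theorem}

\begin{remark}[Instability of radial focusing]
Let $F$ be bounded, continuous and non-decreasing on $[0,\infty)$, and let it vanish exactly on $[0,1]$. The initial pressures $F(\xi^2+(1+\epsilon)y^2)$ satisfy~\eqref{i1}--\eqref{i3} for every $\epsilon>0$, and they tend uniformly to the radial datum $F(|x|^2)$ as $\epsilon\to0$. For each of them the growth exponent at the closing point is $1$, whereas it is $2-\alpha<1$ in~\eqref{AGsol}. This proves {\rm(A)} in the nonlinear sense. In the plane, the assumptions also hold for $\min\{1,(r-1-\epsilon\cos2\varphi)_+\}$, where $\varphi$ is the polar angle and $0<\epsilon\leq1/5$. Up to truncation, these are the data of~\cite{BAA} with wave number two.
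\end{remark}

The second theorem describes what happens instead, and proves (B).

\begin{theorem}[Shape of the closing hole]\label{t2}
Under the assumptions of Theorem~\ref{t1} there exist $c_*,k_*\in(0,\infty)$ with the following properties.
\begin{itemize}
\item[(1)] As $R\to0$, $R^{-1}P(Rx,T+Rt)\to c_*(|y|+c_*t)_+$ locally uniformly in $\mathbb{R}^n\times(-\infty,0]$.
\item[(2)] As $x\to0$,
\begin{equation*}
c_*\big(T-\mathcal T(x)\big)=(1+o(1))\Big(|y|+\frac{k_*}{2}|x'|^2\Big).
\end{equation*}
\item[(3)] As $t\uparrow T$, in the Hausdorff distance,
\begin{equation*}
\Big\{\Big(\frac{x'}{\sqrt{T-t}},\frac{y}{T-t}\Big):(x',y)\in H(t)\Big\}\longrightarrow\Big\{|y|+\frac{k_*}{2}|x'|^2\leq c_*\Big\}.
\end{equation*}
The semi-axes of $H(t)$ are asymptotic to $c_*(T-t)$ and $\sqrt{2c_*(T-t)/k_*}$.
\end{itemize}
\end{theorem}

\begin{remark}
No smoothness or non-degeneracy of $\rho_0$ is required. Some hypothesis such as~\eqref{i3} is necessary, since a planar hole with the symmetry of a square keeps that symmetry. We make no claim for data violating~\eqref{i2}--\eqref{i3}, and we do not describe the rounded tips of the hole on scales finer than those in {\rm(3)}.
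\end{remark}

\section{Anisotropic scaling and flattening}\label{flat}
From now on~\eqref{i1}--\eqref{i3} hold, $s:=T-t$, and $\Omega:=\{(x,t):t>0,\ \rho(x,t)>0\}$. We call the space-time set $\{\rho=0\}$ the hole.

\paragraph{The potential.}
The next two lemmas are proved in the Appendix.

\begin{lemma}[Monotonicity]\label{mon}
For each $t$, $\rho(\cdot,t)$ depends only on $(\xi,|y|)$ and is non-decreasing in both variables. On each sphere $\partial B_R$ it is non-decreasing in $|y|$. Moreover $0<(\rho^m)_\xi/\xi<(\rho^m)_y/y$ in $\Omega$, where the quotients are extended to $\{\xi y=0\}$ by continuity.
\end{lemma}

\begin{lemma}[Integrated Aronson--B\'enilan estimate]\label{LY}
For $0<t<T$ we have $\displaystyle P(x,t)\leq\frac Tt\,\frac{r^2}{4s}$.
\end{lemma}

Fix $r_0>0$ with $B_{3r_0}\subset H(0)$ and define, for $|x|\leq2r_0$,
\begin{equation*}
w(x,t):=\int_0^t\rho^m(x,t')\,dt',\qquad U:=\frac{w_\xi}{\xi},\qquad V:=\frac{w_y}{y},\qquad Z:=\frac{U_y}{y}=\frac{V_\xi}{\xi}.
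\end{equation*}
Then $\Delta w=\rho$ and $w_t=(\Delta w)^m$. The function $w$ is smooth in $\Omega$ and, by (F2), vanishes exactly on the hole. The extension of $\rho$ by zero to $t<0$ is a local solution in $B_{3r_0}$. Thus (F3) and Schauder estimates show that $D_x^2w$, $U$ and $V$ are continuous on $\overline{B_{2r_0}}\times[0,T]$. On the hole $D_x^2w$ is non-negative with zero trace, so $D^2_xw$, $U$ and $V$ vanish there. Integrating Lemma~\ref{mon} in time, we see that $V$ is non-decreasing in $t$ and that
\begin{equation}\label{UV}
0<U<V\quad\text{in }\Omega.
\end{equation}

Let $a:=m\rho^{m-1}=(m-1)P$. For $i,j\in\{0,2\}$ put
\begin{equation*}
\Delta_{ij}:=\Delta+\frac i\xi\partial_\xi+\frac jy\partial_y,\qquad L_{ij}:=\partial_t-a\Delta_{ij}.
\end{equation*}
Here $\Delta_{ij}$ is the Laplacian of $\mathbb{R}^{n-1+i}\times\mathbb{R}^{1+j}$, acting on functions that are radial in each enlarged factor. Whenever we use $L_{ij}$ we work in that space, where $\{\xi y=0\}$ is not a singular set. Differentiating $w_t=(\Delta w)^m$, and using $w_{x_1}=x_1U$ and $w_{x_1y}=x_1yZ$, we obtain in $\Omega$
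\begin{equation}\label{eqs}
\begin{aligned}
&L_{00}w_t=L_{00}w_{x_l}=0,\qquad L_{20}U=L_{02}V=0,\qquad L_{ij}w\leq-(m-1)\rho^m,\\
&L_{22}U=L_{22}V=-2aZ,\qquad L_{22}Z=m(m-1)\rho^{m-2}\frac{\rho_\xi\rho_y}{\xi y}\geq0.
\end{aligned}
\end{equation}
In particular $L_{22}(V-U)=0$, and therefore $L_{20}\big(y(V-U)\big)=0$.

\begin{remark}
The derivative of $w$ along rotations of the $(x_1,y)$-plane is $x_1y(V-U)$. Its derivative along the dilations that stretch one diagonal of this plane and compress the other is $x_1y(V+U)$. By~\eqref{eqs}, $V+U$ is a sub-solution wherever $Z\geq0$, and $Z$ is itself a super-solution.
\end{remark}

Since $\Delta_{02}V=\rho_y/y\geq0$ in $\Omega$, the continuous function $V(\cdot,t)\geq0$ is subharmonic as a function on $\mathbb{R}^{n+2}$. For $0<r=|x|\leq r_0$, the mean value inequality and the divergence theorem give
\begin{equation}\label{Vb}
V(x,t)\leq\frac{C}{r^{n+2}}\int_{B_{2r}}yw_y\leq\frac{C}{r^{n+2}}\int_{B_{2r}}x\cdot\nabla w\leq C\sup_{B_{2r}}\rho(\cdot,t).
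\end{equation}

\paragraph{Fundamental lemmas.}
Set $\beta:=2+\frac1{m-1}$. The equation $w_t=(\Delta w)^m$ is invariant under $w\mapsto R^{-\beta}w(Rx,Rt)$.

\begin{lemma}[Localization]\label{loc}
For each $\Lambda>0$ there is $\varepsilon=\varepsilon(m,n,\Lambda)>0$ with the following property. Let $D$ be a relatively open subset of $\Omega\cap\big(B_R(x_0)\times(t_0-\Lambda R,t_0]\big)$, and let $L_{ij}z\geq0$ in $D$. Suppose that at each point of $\overline D\setminus D$
\begin{equation*}
\liminf(z-w)\geq0\ \text{ if }|x-x_0|<R,\qquad \liminf(z-w)\geq-\varepsilon R^\beta\ \text{ if }|x-x_0|=R.
\end{equation*}
Then $z\geq w$ at every point of $D$ with $|x-x_0|\leq R/2$.
\end{lemma}
\begin{proof}
By scaling let $R=1$. Fix $\bar x$ with $|\bar x-x_0|\leq1/2$ and put
\begin{equation*}
\bar w:=\varepsilon_1\Big(2+\frac{t-t_0}{\Lambda}\Big)|x-\bar x|^q,\qquad q:=\frac{2m}{m-1}.
\end{equation*}
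Since $(q-2)m=q$, we have $\bar w_t\geq(\Delta_{ij}\bar w)^m$ if $\varepsilon_1=\varepsilon_1(m,n,\Lambda)$ is small. Young's inequality gives $a\Delta_{ij}\bar w\leq(m-1)\rho^m+(\Delta_{ij}\bar w)^m$. Hence $L_{ij}(z-w+\bar w)\geq0$ by~\eqref{eqs}. With $\varepsilon:=2^{-q}\varepsilon_1$, the lower limit of $z-w+\bar w$ on $\overline D\setminus D$ is non-negative. We apply the weak maximum principle and evaluate at $x=\bar x$.
\end{proof}

The choice $z=0$ yields the implication
\begin{equation}\label{nd}
B_R(x_0)\subset H(t_0-\Lambda R)\ \text{ and }\ \sup_{B_R(x_0)}w(\cdot,t_0)\leq\varepsilon R^\beta\quad\Longrightarrow\quad w(x_0,t_0)=0.
\end{equation}

\begin{lemma}[Comparison up to the free boundary]\label{bh}
Let $R\leq r_0$ and $\mathcal C:=\overline{B_R}\times[0,T]$. Let $f,g$ be smooth in $\Omega\cap\mathcal C$, with $L_{ij}f\leq0\leq L_{ij}g$ and $g>0$. Suppose that $\limsup f\leq0$ at each point of the hole in $\mathcal C$. Then, for some constant $K$, we have $f\leq Kg$ in $\Omega\cap\mathcal C\cap\{r\leq R/2\}$.
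\end{lemma}
\begin{proof}
Take $\varepsilon$ from Lemma~\ref{loc} with $\Lambda=T/R$. The set $\{f+w\geq\varepsilon R^\beta\}$ is a compact subset of $\Omega\cap\mathcal C$. Choose $K$ such that $Kg\geq f+w$ on it, and apply Lemma~\ref{loc} to $z=Kg-f$.
\end{proof}

\paragraph{Persistence and growth of the elongation.}
A radial solution has $U=V$. We first show that $U/V$ stays away from $1$ until the closing time.

\begin{proposition}[Scaling inequality]\label{p1}
Let $r_1:=r_0/16$. There are $K\geq1$ and $\kappa<1$ such that in $\Omega\cap(\overline{B_{r_1}}\times(0,T])$
\begin{equation}\label{four}
Z\geq-KV,\qquad U\leq\kappa V,\qquad |\nabla w|\leq Kw_t,\qquad |w_y|\leq KU.
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1.} We show that $\liminf Z\geq0$ at the hole. We work in $\mathbb{R}^{n+1}\times\mathbb{R}^3$. The function $g_0:=1/(\xi|y|)$ is superharmonic there and is integrable on $\partial B_{r_0}$. Let $g_1\geq0$ be its Poisson integral in $B_{r_0}$. For $\eta,\eta'>0$ consider
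\begin{equation*}
z:=K_\eta(V-U)+Z+\eta g_1+\eta'g_0\quad\text{in }D:=\Omega\cap\big(B_{r_0}\times(0,T]\big)\cap\{\xi|y|>0\}.
\end{equation*}
By~\eqref{eqs}, $L_{22}z\geq0$. At points of $\Omega$ with $\xi|y|=0$ we have $z\to+\infty$. Since $|Z|\leq|D^2w|g_0$, we have $z\geq0$ near the hole.

At the remaining points of $\partial B_{r_0}\times(0,T]$ we have $g_1=g_0$. Thus $z\geq0$ at those where $|D^2w|<\eta$. The points where $|D^2w|\geq\eta$ or $w\geq\varepsilon r_0^\beta$ form a compact subset of $\Omega$. By~\eqref{UV} we can choose $K_\eta$, independently of $\eta'$, so that $z\geq w$ on this set. We apply Lemma~\ref{loc} and let $\eta'\to0$, which gives
\begin{equation*}
-Z\leq K_\eta(V-U)+C\eta\quad\text{for }r\leq r_0/2.
\end{equation*}
As $V-U$ tends to zero at the hole and $\eta$ is arbitrary, the claim follows for $r<r_0/2$.

\emph{Step 2.} Lemma~\ref{bh} with $f=-Z$ and $g=V-U$ gives $-Z\leq K(V-U)\leq KV$ for $r\leq r_0/8$. Consequently $L_{22}(V+U)=-4aZ\leq C(V-U)$, so $f:=V+U-Ct(V-U)$ is a sub-solution. Lemma~\ref{bh} now yields $V+U\leq C(V-U)$ for $r\leq r_1$. This is the second inequality.

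The third follows from Lemma~\ref{bh} with $L_{00}$, $f=\pm w_{x_l}$ and $g=w_t$. For the fourth we take $L_{20}$, $f=\pm y(V-U)$ and $g=U$, and use $(1-\kappa)|w_y|\leq|y|(V-U)$.
\end{proof}

By the third inequality, $w(lx,T-Kl|x|)$ is non-increasing in $l\geq0$. Hence
\begin{equation}\label{cone}
\rho(x,t)=0\quad\text{if }r\leq r_1\text{ and }Kr\leq s.
\end{equation}

The next proposition is the main estimate of the paper. The term $-2aZ$ in~\eqref{eqs} improves the ratio $U/V$ wherever $V$ varies appreciably in space. Lemma~\ref{LY} provides a corrector for the regions where it does not.

\begin{proposition}[Flattening]\label{p2}
There are $\sigma\in(0,1)$ and $r_2,C>0$ such that $U\leq Cr^\sigma V$ in $B_{r_2}\times[0,T]$.
\end{proposition}
\begin{proof}
\emph{Step 1. The barrier.} Set $X:=sV^{m-1}/r^2$. By~\eqref{Vb}, Lemma~\ref{LY} and the monotonicity of $V$ in $t$, there is $X_0$ such that $0\leq X\leq X_0$ for $0<r\leq r_1$ and $t\leq T$. Put
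\begin{equation*}
\nu_0:=\min\Big\{1,\frac1{m-1}\Big\},\qquad c_0:=\frac{(n+3)^{1-m}}{m},
\end{equation*}
and choose $C_0>0$ such that $(m-1)(\nu^2-1)-2(n+2+2\nu)\geq-C_0$ for all $\nu\in\mathbb{R}$. Let $G(X):=N'e^{NX}$, where $N=C_0^2/(2c_0)$ and $N'Nc_0=2(n+7)$. Then
\begin{equation}\label{Gineq}
c_0G'-C_0XG'+X^2G''=G'\,(c_0-C_0X+NX^2)\geq n+7\quad\text{for }X\geq0.
\end{equation}
Let $C_1:=1+(m+1)X_0G'(X_0)$. We fix $\sigma>0$, and then $r_2\leq r_1$, so small that
\begin{equation}\label{choice}
\sigma C_1\leq\frac{\nu_0}{4},\qquad \frac{(1-\kappa)\nu}{\sigma}>C_0X_0G'(X_0)+n+3+2\nu\ \text{ for all }\nu\geq\nu_0,\qquad 2Kr_2^2\leq\sigma.
\end{equation}
Define
\begin{equation*}
\Psi:=\log\frac r{r_2}+G(X_0)-G(X),\qquad E:=e^{\sigma\Psi},\qquad z:=EV-U.
\end{equation*}
Since $(r/r_2)^\sigma\leq E\leq Cr^\sigma$, it suffices to prove $z\geq0$.

The function $z$ is continuous on $\overline{B_{r_2}}\times[0,T]$, vanishes on the hole and is non-negative for $r=r_2$. Suppose that it has a negative minimum. This is attained at a point of $\Omega$ with $0<r<r_2$, where
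\begin{equation}\label{atmin}
\nabla z=0,\qquad L_{22}z\leq0,\qquad E<U/V\leq\kappa.
\end{equation}
All quantities below are evaluated at this point. We write
\begin{equation*}
v:=\log V,\qquad \nu:=r|\nabla v|,\qquad \chi:=(m-1)v-2\log r,\qquad \zeta:=\frac{r^2Z}{EV},
\end{equation*}
so that $X=se^\chi$. By~\eqref{four} and~\eqref{choice}, $\zeta\geq-Kr_2^2\geq-\sigma/2$.

\emph{Step 2. First-order conditions.} From $\nabla\Psi=\nabla\log r-XG'\nabla\chi$ we get $r|\nabla\Psi|\leq C_1(1+\nu)$. The condition $\nabla z=0$ reads $\nabla U=EV(\nabla v+\sigma\nabla\Psi)$. Since $V_\xi=\xi Z$ and $U_y=yZ$, it follows that
\begin{equation*}
v_\xi=\frac{E\zeta\xi}{r^2},\qquad v_y=\frac{\zeta y}{r^2}-\sigma\Psi_y,\qquad\text{and so}\qquad \nu\leq|\zeta|+\frac{\nu_0}{4}(1+\nu).
\end{equation*}
Together with $\zeta\geq-\sigma/2$, this gives
\begin{equation}\label{case1}
\zeta\geq\nu/2\quad\text{if }\nu>\nu_0.
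\end{equation}
If $\nu\leq\nu_0$, then $\xi U_\xi\leq2V$ and $yV_y\leq V$. As $\rho=(n-1)U+\xi U_\xi+V+yV_y$, we obtain
\begin{equation}\label{case2}
\rho\leq(n+3)V\quad\text{and}\quad r|\nabla\chi|\geq2-(m-1)\nu\geq1\qquad\text{if }\nu\leq\nu_0.
\end{equation}

\emph{Step 3. Second-order condition.} Let $\mathcal M:=\Delta_{22}+2\nabla v\cdot\nabla-a^{-1}\partial_t$. By~\eqref{eqs},
\begin{equation}\label{Lz}
\frac{L_{22}z}{aEV}=-\sigma\mathcal M\Psi-\sigma^2|\nabla\Psi|^2+\frac{2(1-E)\zeta}{r^2}.
\end{equation}
The space dimension is now $n+4$, so $r^2\mathcal M\log r\leq n+2+2\nu$. The equation for $V$ gives $r^2\mathcal Mv=\nu^2+2r^2Z/V\geq\nu^2-1$. Hence $r^2\mathcal M\chi\geq-C_0$. Moreover, using $2\sigma\leq1$ and $2\sigma XG'\leq1$,
\begin{align*}
\mathcal M\big(G(X)\big)&=\frac{G'e^\chi}{a}+XG'\mathcal M\chi+(XG'+X^2G'')|\nabla\chi|^2,\\
\sigma r^2|\nabla\Psi|^2&\leq1+XG'r^2|\nabla\chi|^2.
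\end{align*}
Inserting these relations into~\eqref{Lz}, we find
\begin{equation*}
\frac{r^2L_{22}z}{\sigma aEV}\geq\frac{G'}{m}\Big(\frac V\rho\Big)^{m-1}-C_0XG'+X^2G''r^2|\nabla\chi|^2-(n+3+2\nu)+\frac{2(1-E)\zeta}{\sigma}.
\end{equation*}
If $\nu>\nu_0$, the right-hand side is positive by~\eqref{case1} and~\eqref{choice}. If $\nu\leq\nu_0$, it is at least $(n+7)-(n+5)-1>0$ by~\eqref{case2} and~\eqref{Gineq}. Both cases contradict~\eqref{atmin}.
\end{proof}

\section{Sharp growth of the pressure}\label{growth}
The function $y^2/(4s)$ in Lemma~\ref{LY} is the envelope of the plane waves $ly-l^2s$, and Proposition~\ref{p2} makes the equation almost one-dimensional on the axis. We therefore compare the pressure on the axis with a plane wave whose speed varies slowly with $y$.

\begin{lemma}[Upper bound]\label{up}
We have $P\leq Cr$ in $\mathbb{R}^n\times[T/2,T]$.
\end{lemma}
\begin{proof}
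\emph{Step 1.} Let $p(y,t):=P(ye_n,t)$. By Lemma~\ref{mon}, $P(x,t)\leq p(r,t)$. Put $\vartheta:=(T/t)^2$ and, for $\lambda_0\geq1$,
\begin{equation*}
\lambda(y):=\lambda_0(1-y^{\sigma/2}),\qquad \Phi(y,t):=\max_{0\leq l\leq\lambda(y)}(ly-l^2s)=
\begin{cases}
y^2/(4s),&y\leq2\lambda s,\\
\lambda y-\lambda^2s,&y\geq2\lambda s.
\end{cases}
\end{equation*}
A small number $y_0\leq r_2/4$ with $y_0^{\sigma/2}\leq1/2$ will be fixed in Step 3, independently of $\lambda_0$. Take $\lambda_*\geq1$ with $\lambda_*y_0>4\sup P$ and $y_0/\lambda_*\leq T/4$. Given $\eta\in(0,T/4)$, let $\lambda_0$ be the least number in $[\lambda_*,\infty)$ for which
\begin{equation}\label{slide}
p\leq\vartheta\Phi\quad\text{on }[0,y_0]\times[T/2,T-\eta].
\end{equation}
It exists by Lemma~\ref{LY}, since $\Phi=y^2/(4s)$ on this set when $\lambda_0$ is large. Inequality~\eqref{slide} and the choice of $\lambda_*$ give $P\leq4\lambda_0r$ in $\mathbb{R}^n\times[T/2,T-\eta]$. So it suffices to show that $\lambda_0=\lambda_*$.

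Suppose that $\lambda_0>\lambda_*$. For smaller parameters, \eqref{slide} can fail only where $y>2\lambda s$. Hence equality holds in~\eqref{slide} at some $(y_1,t_1)$ with $y_1\geq2\lambda s>0$. Lemma~\ref{LY} and $\vartheta>T/t$ exclude $y_1=2\lambda s$. At this point
\begin{equation}\label{contact}
s\leq y_1/\lambda_0,\qquad \lambda_0y_1/4\leq p\leq4\lambda_0y_1.
\end{equation}
In particular $y_1<y_0$ and $t_1\geq3T/4$.

\emph{Step 2.} We estimate the transverse Laplacian at $(y_1e_n,t_1)$. The constants below do not depend on $\lambda_0$, $y_0$ or $\eta$. The function $(\lambda_0y_1)^{-1}P(y_1x,t_1+y_1t/\lambda_0)$ solves~\eqref{pe}. It is at most $4|x|$ for $-1\leq t\leq0$ and at least $1/4$ at $(e_n,0)$. By (F3), it is H\"older continuous and bounded below in a backward cylinder of fixed size at $(e_n,0)$. In this cylinder we apply the interior Schauder estimate to $L_{20}U=0$. By Proposition~\ref{p2} and~\eqref{Vb}, the result is $|\Delta_{20}U|\leq Cy_1^{\sigma-2}\rho$ at $(y_1e_n,t_1)$. On the axis,
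\begin{equation*}
\rho\,\Delta_{x'}P=\Delta_{x'}\rho^m=(n-1)U_t=(n-1)a\Delta_{20}U.
\end{equation*}
Therefore $\Delta_{x'}P\leq C\lambda_0y_1^{\sigma-1}$ at the contact point.

\emph{Step 3.} At the same point, $\Phi_t=\lambda^2$ and $\Phi_y=\lambda+\lambda'(y_1-2\lambda s)\in[0,\lambda]$, while
\begin{equation*}
\Phi_{yy}=2\lambda'+\lambda''(y_1-2\lambda s)-2(\lambda')^2s\leq2\lambda'+\lambda''y_1\leq-\frac\sigma2\lambda_0y_1^{\sigma/2-1}.
\end{equation*}
The contact gives $p_t\geq\vartheta\lambda^2-2p/t_1$, $p_y=\vartheta\Phi_y$ and $p_{yy}\leq\vartheta\Phi_{yy}$. By~\eqref{pe} and~\eqref{contact},
\begin{equation*}
(m-1)p\,\lambda_0\Big(\frac\sigma2y_1^{\sigma/2-1}-Cy_1^{\sigma-1}\Big)\leq(\vartheta^2-\vartheta)\lambda^2+\frac{2p}{t_1}\leq C\lambda_0y_1.
\end{equation*}
For small $y_0$ the left-hand side is at least $c\lambda_0^2y_1^{\sigma/2}$. Since $\lambda_0\geq1$, this is a contradiction if $y_0$ is small enough.
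\end{proof}

\begin{lemma}[Lower bound]\label{low}
For $0<y\leq r_1$ we have $w_y(ye_n,T)\geq cy^{\beta-1}$ and $P(ye_n,T)\geq cy$.
\end{lemma}
\begin{proof}
If $\rho(ye_n,T)=0$ for some $y>0$, then $B_y\subset H(T)$ by Lemma~\ref{mon}. By finite propagation this contradicts the definition of $T$. Hence $g(y):=y^{n-1}w_y(ye_n,T)$ is positive by~\eqref{UV}. On the axis $\rho=w_{yy}+(n-1)U$, so~\eqref{UV} and~\eqref{four} give
\begin{equation*}
g'\geq y^{n-1}\rho\geq y^{n-1}(w_y/K)^{1/m}=K^{-1/m}y^{(n-1)(1-1/m)}g^{1/m}.
\end{equation*}
Integration yields $w_y\geq cy^{m/(m-1)}=cy^{\beta-1}$. The bound for $P$ follows from $\rho^m\geq w_y/K$.
\end{proof}

\begin{proof}[\underline{\textbf{Proof of Theorem~\ref{t1}}}]
The two inequalities are contained in Lemmas~\ref{up} and~\ref{low}.
\end{proof}

\section{Shape of the closing hole}\label{shape}
The level sets of $w$ near the axis have speed $w_t/w_y$ and curvature $U/w_y$. We show that both ratios have positive limits at $(0,T)$, in the sense of Proposition~\ref{p3} below. They are singular on the plane $\{y=0\}$, where the two fronts have already met, so we must first show that this plane has little influence.

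\paragraph{Rescaled solutions.}
For small $R>0$ let
\begin{equation*}
w_R(x,t):=R^{-\beta}w(Rx,T+Rt),\qquad Q_l:=\overline{B_l}\times[-Kl,0],\qquad Q_l^+:=Q_l\cap\{y\geq0\}.
\end{equation*}
The pressure corresponding to $w_R$ is $R^{-1}P(Rx,T+Rt)$. Until the end of Lemma~\ref{step}, the symbols $w,\rho,a,U,V,\Omega$ refer to the rescaled solution, and all constants are independent of $R$. By~\eqref{four}, \eqref{cone}, Proposition~\ref{p2} and Lemma~\ref{up}, we have in $Q_1$
\begin{equation}\label{unif}
\rho=0\ \text{ if }Kr\leq-t,\qquad w+|\nabla w|\leq Cw_t\leq C,\qquad U\leq CR^\sigma V.
\end{equation}
The bound $w\leq Cw_t$ follows from $w=\int_{-K}^t\rho^m$ and (F2).

By (F3), the functions $\rho$ are equicontinuous on bounded subsets of $\{t\leq0\}$. So are the gradients $\nabla w$, because $w$, $\Delta w$ and $w_t$ are locally bounded. By Lemma~\ref{low} we can thus fix $\tau_0\in(0,K/2)$ such that
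\begin{equation}\label{A}
w_y(A)\geq c\quad\text{and}\quad\rho(A)\geq c,\qquad\text{where }A:=(e_n/2,-\tau_0).
\end{equation}
Set $\theta:=\tau_0/(4K)<1/8$. We treat two cases at once:
\begin{equation}\label{cases}
(\mathcal L,f,h)=(L_{00},\ w_t,\ w_y)\qquad\text{or}\qquad(\mathcal L,f,h)=\big(L_{20},\ U,\ y(V-U)\big).
\end{equation}
In both cases $\mathcal Lf=\mathcal Lh=0$ in $\Omega$, and $(1-CR^\sigma)w_y\leq h\leq w_y$ in $Q_1^+$.

\begin{lemma}[Smallness on the collision plane]\label{equ}
For $z\in\{w,w_t,U\}$,
\begin{equation*}
\sup_{Q_{1/2}\cap\{y=0\}}z\leq CR^{\sigma/4}\sup_{Q_1}z.
\end{equation*}
\end{lemma}
\begin{proof}
The function $z$ is a sub-solution for $L_{00}$ or $L_{20}$, and it vanishes on the hole. Normalize it by $\sup_{Q_1}z=1$. By~\eqref{unif}, $w$ is non-increasing in $\xi$ along the ellipses $y^2+CR^\sigma\xi^2=\mathrm{const}$. Hence $w(x,t)\leq w(CR^{\sigma/2}e_n,t)$ for $x\in B_1\cap\{y=0\}$. The right-hand side vanishes for $t\leq-\tau$, where $\tau:=CKR^{\sigma/2}$.

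For $t\leq-\tau$ we compare $z$, in each half of $B_1$, with the harmonic function equal to $0$ on the flat boundary and to $1$ on the curved boundary. This gives $z\leq C|y|$ in $B_{3/4}$. For $-\tau\leq t\leq0$ and $\bar x\in\overline{B_{1/2}}\cap\{y=0\}$, we compare $z$ in $B_{3/4}$ with
\begin{equation*}
C\Big(\sqrt{|x-\bar x|^2+\tau}+C'\,\frac{t+\tau}{\sqrt\tau}\Big).
\end{equation*}
This is a super-solution for large $C'$, because $a\leq C$. Thus $z(\bar x,t)\leq C\sqrt\tau$.
\end{proof}

\begin{lemma}[Improvement of oscillation]\label{step}
There are $\mu\in(0,1)$ and $C_2,C_3\geq1$ such that the following holds for small $R$. Let $z$ be continuous in $Q_1^+$, vanish on the hole, and satisfy $\mathcal Lz=0$ in $\Omega\cap Q_1\cap\{y>0\}$. Assume that, for some $\delta>0$ and $\iota\in\{0,1\}$,
\begin{equation*}
z\geq-\delta\ \text{ in }Q_1^+,\qquad z(A)+\delta\geq\iota h(A).
\end{equation*}
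Put $\mu':=\mu\iota+C_2\delta$, and let $e(t)$ be the supremum of $(\mu'w-z)_+$ over the points of $Q_{2\theta}\cap\{y=0\}$ with time at most $t$. Then
\begin{equation*}
z\geq(\mu\iota-C_3\delta)h-e(t)\quad\text{in }Q_\theta^+.
\end{equation*}
\end{lemma}
\begin{proof}
Let $\varepsilon':=\varepsilon(m,n,K)(2\theta)^\beta$, with $\varepsilon$ from Lemma~\ref{loc}, and let $C_2:=1+2/\varepsilon'$. By~\eqref{unif} there is $\eta>0$ such that $w+h\leq\varepsilon'/2$ in $Q_1^+\cap\{\rho\leq\eta\}$.

Let $(\bar x,\bar t)\in Q_{2\theta}^+$ satisfy $\rho(\bar x,\bar t)\geq\eta$. We join $A$ to this point by first increasing the time to $\bar t\geq-\tau_0/2$, then increasing $\xi$, and finally decreasing $y$. By~\eqref{A}, (F2) and Lemma~\ref{mon}, $\rho\geq c$ on this path. By equicontinuity a similar bound holds in backward cylinders of fixed size at its points. For small $R$ these cylinders avoid $\{y=0\}$, by Lemma~\ref{equ} applied to $w_t=\rho^m$. Applying the Krylov--Safonov Harnack inequality to $z+\delta$ and to $h$ along a chain in their union, we get
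\begin{equation}\label{harn}
z\geq c\iota-\delta\quad\text{and}\quad h\geq c\qquad\text{in }Q_{2\theta}^+\cap\{\rho\geq\eta\}.
\end{equation}

Fix $t_0\in[-K\theta,0]$ and set $\tilde z:=z-(\mu\iota-C_3\delta)h+e(t_0)$. If $\mu$ is small and $C_3$ is large, \eqref{harn} gives $\tilde z\geq\mu'w$ where $\rho\geq\eta$. Where $\rho\leq\eta$ we have
\begin{equation*}
\tilde z\geq-\delta-\mu\iota h\geq-\mu'(\varepsilon'/2+h)\geq\mu'(w-\varepsilon').
\end{equation*}
Finally, $\tilde z\geq\mu'w$ on the hole and, for $t\leq t_0$, on $\{y=0\}$. Lemma~\ref{loc}, applied to $\tilde z/\mu'$ in $\Omega\cap\{y>0,\ r<2\theta,\ t\leq t_0\}$, yields $\tilde z\geq0$ for $r\leq\theta$.
\end{proof}

\paragraph{Limits of the speed and of the curvature.}
We return to the original solution. For $f,h$ as in~\eqref{cases} we write $f_R:=R^{1-\beta}f(Rx,T+Rt)$, and we define $h_R$ in the same way. Then $h_R$ is the function $h$ associated with $w_R$, while $f_R$ is $\partial_tw_R$ or $(R\xi)^{-1}\partial_\xi w_R$.

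\begin{proposition}[Expansion at the closing point]\label{p3}
There are $\gamma\in(0,\sigma/4]$ and $c_*,k_*>0$ such that, for small $R$,
\begin{equation}\label{exp}
\sup_{Q_1^+}|f_R-\ell h_R|\leq CR^\gamma,
\end{equation}
where $\ell=c_*$ in the first case of~\eqref{cases} and $\ell=k_*$ in the second.
\end{proposition}
\begin{proof}
Let $\delta:=\mu/(4C_3)$, and choose $\gamma\leq\sigma/4$ with $\theta^\gamma\geq1-\mu/4$. For a small $R_0$ put
\begin{equation*}
R_j:=\theta^jR_0,\qquad \omega_j:=\theta^{j\gamma}\delta^{-1}\sup_{Q_1}f_{R_0}.
\end{equation*}
We construct numbers $\ell_j$, with $\ell_0=0$ and $|\ell_{j+1}-\ell_j|\leq\omega_j$, such that
\begin{equation}\label{ind}
|f_{R_j}-\ell_jh_{R_j}|\leq\omega_j(h_{R_j}+\delta)\quad\text{in }Q_1^+.
\end{equation}
This is clear for $j=0$. Assume it up to $j$, and omit the index $R_j$. The functions $z_\pm:=h\pm(f-\ell_jh)/\omega_j$ are at least $-\delta$, and one of them is at least $h$ at $A$. We apply Lemma~\ref{step} to that one with $\iota=1$, and to the other with $\iota=0$. In $Q_\theta^+$ they are then bounded below by $\frac34\mu h-e$ and $-\frac14\mu h-e$ respectively, where $e$ is the larger of the two values $e(0)$. With $\ell_{j+1}:=\ell_j\pm\mu\omega_j/2$ and the appropriate sign, this means
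\begin{equation*}
|f-\ell_{j+1}h|\leq\omega_j\big((1-\mu/4)h+e\big)\quad\text{in }Q_\theta^+.
\end{equation*}
On $\{y=0\}$ we have $z_\pm=\pm f/\omega_j$. Also $|\ell_j|\leq C\omega_0$, so~\eqref{ind} gives $\sup_{Q_1}f\leq C\omega_0$. By Lemma~\ref{equ},
\begin{equation*}
e\leq CR_j^{\sigma/4}\big(1+\omega_0/\omega_j\big)\leq CR_0^{\sigma/4},
\end{equation*}
with $C$ independent of $j$ and $R_0$. We fix $R_0$ so that $CR_0^{\sigma/4}\theta^{1-\beta}\leq\theta^\gamma\delta$. Rescaling by $\theta$ then gives~\eqref{ind} for $j+1$.

Hence $\ell_j$ converges to some $\ell$, and~\eqref{exp} follows. By~\eqref{four}, $h\leq Kf$ in both cases. Evaluating~\eqref{exp} at $A$ and letting $R\to0$, we obtain $\ell\geq1/K$.
\end{proof}

\begin{proposition}[Pointwise estimates]\label{p4}
There is $M>0$ such that, for small $R$ and for $x\in B_{4R}$ with $y\geq0$,
\begin{align}
w_t&\geq(c_*-CR^\gamma)w_y&&\text{if }s\geq0,\label{speed}\\
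|U-k_*w_y|&\leq CR^\gamma w_y&&\text{if }s\geq MR^2.\label{curv}
\end{align}
\end{proposition}
\begin{proof}
We apply Lemma~\ref{step} to $z=\pm(f_R-\ell h_R)$, with $\iota=0$ and $\delta=CR^\gamma$. For $z=\partial_tw_R-c_*\partial_yw_R$ and small $R$, \eqref{unif} gives $z\geq\mu'w_R$ on $\{y=0\}$. So $e=0$, and $\partial_tw_R\geq(c_*-CR^\gamma)\partial_yw_R$ in $Q_\theta^+$.

In the second case of~\eqref{cases}, \eqref{exp} and~\eqref{unif} give $R^{-1}\partial_{x_1}w_R\leq C\partial_tw_R+CR^\gamma$ in $Q_1$. For large $C'$ and small $R$, Lemma~\ref{loc} therefore applies to $C'\partial_tw_R-R^{-1}\partial_{x_1}w_R$. It shows that $\partial_{x_1}w_R\leq C'R\,\partial_tw_R$ in $Q_{1/2}$. Since $w_R(0,0)=0$, the disc $\overline{B_{1/2}}\cap\{y=0\}$ lies in the hole for $t\leq-C'R$. For these times $e(t)=0$ with either sign of $z$, and hence $|f_R-k_*h_R|\leq CR^\gamma h_R$ in $Q_\theta^+$.

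To conclude, we recall that $h_R=(1+O(R^\sigma))\partial_yw_R$, return to the original variables, and replace $R$ by $4R/\theta$. At times earlier than those in $Q_\theta$, all terms vanish by~\eqref{cone}.
\end{proof}

For $l>0$ let $W_l\in C^2(\mathbb{R})$ be the potential of the plane wave with speed $l$, defined by
\begin{equation*}
W_l(d)=0\ \text{ for }d\leq0,\qquad W_l''(d)=\Big(\frac{m-1}{m}\,l\,d_+\Big)^{\frac1{m-1}}.
\end{equation*}
It satisfies $lW_l'=(W_l'')^m$.

\begin{proof}[\underline{\textbf{Proof of Theorem~\ref{t2}}}]
\emph{Step 1. The blow-up.} Along a subsequence of any sequence $R\to0$, the functions $w_R$, $\nabla w_R$, $\Delta w_R$ and $\partial_tw_R$ converge locally uniformly in $\{t\leq0\}$. The limit is independent of $x'$ by Proposition~\ref{p2}. By~\eqref{exp} it has the form $W(|y|+c_*t)$, with $c_*W'=(W'')^m$. Since $w_R(0,t)=0$, $W$ vanishes on $(-\infty,0]$. By Lemma~\ref{low}, $W'>0$ on $(0,\infty)$. Therefore $W=W_{c_*}$, and (1) follows.

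Fix a small $\eta>0$. We claim that, for all sufficiently small $y,s\geq0$,
\begin{equation}\label{axis}
w(ye_n,t)\leq W_{c_*+\eta}\big(y-(c_*-\eta)s\big),\qquad\text{and}\qquad w(ye_n,t)>0\ \text{ if }y>(c_*+\eta)s.
\end{equation}
Rescale with $R=y+s$. The second assertion follows from the uniform convergence just proved. So does the first where $y\geq(c_*-\eta/2)s$, since the limit satisfies it strictly there. Where $y\leq(c_*-\eta/2)s$, the limit vanishes in a ball of fixed radius, so $w_R=0$ by~\eqref{nd} and~\eqref{cone}.

\emph{Step 2. Points away from the tips.} Let $x_0$ have coordinates $\xi_0$ and $y_0\geq0$, and set
\begin{equation*}
R:=|x_0|,\qquad d_0:=y_0+\frac{k_*}{2}\xi_0^2,\qquad S:=T-\mathcal T(x_0).
\end{equation*}
Note that $d_0\geq cR^2$. We show that $|c_*S-d_0|\leq C\eta d_0$ when $R$ is small, with $C$ independent of $\eta$. This will prove (2). Integrating~\eqref{curv} along parabolas, we get for $x\in B_{2R}$ and $s\geq MR^2$
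\begin{equation}\label{sand}
w\Big(\big(|y|+\tfrac{k_*-\eta}{2}\xi^2\big)e_n,t\Big)\leq w(x,t)\leq w\Big(\big(|y|+\tfrac{k_*+\eta}{2}\xi^2\big)e_n,t\Big).
\end{equation}
If $d_0\geq2c_*MR^2$, we may use~\eqref{sand} and~\eqref{axis} at the two times with $s=(1\pm C\eta)d_0/c_*$, and the claim follows.

\emph{Step 3. Points near the tips.} Let $d_0<2c_*MR^2$ and put $s_1:=4MR^2$. By~\eqref{speed}, for $0\leq s\leq s_1$,
\begin{equation*}
w(x_0,T-s)\geq w\big(x_0+(c_*-\eta)(s_1-s)e_n,\,T-s_1\big).
\end{equation*}
By~\eqref{sand} and~\eqref{axis}, the right-hand side is positive when $c_*s\leq d_0-C\eta R^2$. Thus $c_*S\geq d_0-C\eta R^2$.

For the opposite inequality we work in $B:=B_{R^{5/4}}(x_0)$, where $\xi^2=\xi_0^2+o(R^2)$. Define
\begin{equation*}
\bar w(x,t):=W_{c_*+\eta}\Big(|y|+\frac{k_*}{2}\xi_0^2+C_4\eta R^2-(c_*+\eta)s\Big),\qquad s_2:=\frac{d_0+(C_4+1)\eta R^2}{c_*}.
\end{equation*}
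By~\eqref{sand} and~\eqref{axis}, we can fix $C_4$, independently of $\eta$, so that $w\leq\bar w$ in $B$ when $s=s_1$. For small $\eta$ we have $s_2<s_1$. While $s_2\leq s\leq s_1$, the function $\bar w$ vanishes for $|y|\leq y_0+\eta R^2$, and so it solves $\bar w_t=(\Delta\bar w)^m$. The convexity of $\rho\mapsto\rho^m$ then gives $L_{00}(w-\bar w)\leq0$ in $\Omega$.

By Lemma~\ref{up}, $a\leq CR$ in $B$. Hence
\begin{equation*}
\psi:=e^{C(s_1-s)/R^2}\sum_{l=1}^n\cosh\big(R^{-3/2}(x-x_0)_l\big)
\end{equation*}
is a super-solution for $L_{00}$. On $\partial B$ we have $\psi\geq\frac12e^{R^{-1/4}/\sqrt n}$ and $w\leq\frac12$. The maximum principle yields $w\leq\bar w+e^{-R^{-1/4}/\sqrt n}\psi$ in $B$ for $s_2\leq s\leq s_1$. In particular,
\begin{equation*}
B_{\eta R^2}(x_0)\subset H(T-s_1),\qquad \sup_{B_{\eta R^2}(x_0)}w(\cdot,T-s_2)\leq Ce^{-R^{-1/4}/\sqrt n}.
\end{equation*}
For small $R$ we can apply~\eqref{nd} with radius $\eta R^2$ and $\Lambda=4M/\eta$. It gives $w(x_0,T-s_2)=0$, that is, $c_*S\leq d_0+C\eta R^2$. This proves (2).

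\emph{Step 4. The hole.} By (2) and Lemma~\ref{mon}, $H(T)=\{0\}$. The compact sets $H(t)=\{\mathcal T\geq t\}$ therefore shrink to the origin as $t\uparrow T$. By (2), $H(t)$ lies between the sets $\{|y|+\frac{k_*}{2}\xi^2\leq(1\pm o(1))c_*s\}$, which proves (3).
\end{proof}

\begin{remark}
Let $b(t)$ be the minor semi-axis. Taking $R=\sqrt{s/M}$ in~\eqref{sand} shows that, near the axis, $\partial H(t)$ lies between the paraboloids $|y|=b(t)-\frac12(k_*\pm o(1))\xi^2$. In this sense the curvature at the ends of the minor axis tends to the non-zero constant $k_*$.
\end{remark}

\appendix
\section*{Appendix: proofs of Lemmas~\ref{mon} and~\ref{LY}}

\begin{proof}[\underline{\textbf{Proof of Lemma~\ref{mon}}}]
The symmetry follows from uniqueness. Put $\Theta:=x_1\partial_y-y\partial_{x_1}$. The measure $\partial_{x_1}\rho_0$ is odd in $x_1$ and non-negative for $x_1>0$. The measure $\Theta\rho_0$ is odd in $x_1$ and in $y$, and non-negative for $x_1,y>0$. The heat semigroup commutes with $\partial_{x_1}$ and $\Theta$, so the approximate data in (F1) have the same properties.

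For a smooth positive solution, let $\phi:=\rho^m$. Both $\partial_{x_1}\phi$ and $\Theta\phi$ solve
\begin{equation}\label{lin}
z_t=a\Delta z+\frac{m-1}{m}\,\frac{\phi_t}{\phi}\,z.
\end{equation}
For the approximate solutions the coefficients are bounded, and both functions grow at most linearly. The maximum principle in the half-space and in the quadrant preserves their signs. Passing to the limit, we find that $\rho$ is non-decreasing in $\xi$, and non-decreasing in $|y|$ on spheres. Together these imply monotonicity in $|y|$ for fixed $\xi$.

In $\Omega$, the smooth non-negative functions $\phi_\xi/\xi$ and $\phi_y/y-\phi_\xi/\xi$ solve~\eqref{lin} with $\Delta$ replaced by $\Delta_{20}$ and $\Delta_{22}$, respectively. The time slices of $\Omega$ increase with $t$. They are connected, being complements of bounded star-shaped sets in dimension at least two. Suppose that one of the two functions vanishes at a point of $\Omega$. By the strong maximum principle it then vanishes in $\Omega$ at all earlier times. Letting $t\to0$, we conclude that $\rho_0$ is independent of $\xi$ or is radial. This contradicts~\eqref{i1} or~\eqref{i3}.
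\end{proof}

\begin{proof}[\underline{\textbf{Proof of Lemma~\ref{LY}}}]
This is the usual integration of a differential Harnack inequality; see~\cite{AuB}. For the approximate solutions, (F2) shows that $q:=tP$ satisfies $q_t\geq|\nabla q|^2/T$ for $t\leq T$. Along the segment from $(x,t)$ to $(0,T)$, the time derivative of $q$ is therefore at least $-Tr^2/(4s^2)$. Hence
\begin{equation*}
tP(x,t)\leq TP(0,T)+\frac{Tr^2}{4s}.
\end{equation*}
We pass to the limit and use $P(0,T)=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AA95} S. B. Angenent and D. G. Aronson, The focusing problem for the radially symmetric porous medium equation, \emph{Comm. Partial Differential Equations} 20 (1995), 1217--1240.
\bibitem{AA01} S. B. Angenent and D. G. Aronson, Non-axial self-similar hole filling for the porous medium equation, \emph{J. Amer. Math. Soc.} 14 (2001), 737--782.
\bibitem{AA03} S. B. Angenent and D. G. Aronson, The focusing problem for the eikonal equation, \emph{J. Evol. Equ.} 3 (2003), 137--151.
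\bibitem{AABL} S. B. Angenent, D. G. Aronson, S. I. Betel\'u and J. S. Lowengrub, Focusing of an elongated hole in porous medium flow, \emph{Phys. D} 151 (2001), 228--252.
\bibitem{AB} D. G. Aronson and Ph. B\'enilan, R\'egularit\'e des solutions de l'\'equation des milieux poreux dans $\mathbb{R}^N$, \emph{C. R. Acad. Sci. Paris S\'er. A-B} 288 (1979), A103--A105.
\bibitem{AGV} D. G. Aronson, O. Gil and J. L. V\'azquez, Limit behaviour of focusing solutions to nonlinear diffusions, \emph{Comm. Partial Differential Equations} 23 (1998), 307--332.
\bibitem{AG} D. G. Aronson and J. Graveleau, A self-similar solution to the focusing problem for the porous medium equation, \emph{European J. Appl. Math.} 4 (1993), 65--81.
\bibitem{AuB} G. Auchmuty and D. Bao, Harnack-type inequalities for evolution equations, \emph{Proc. Amer. Math. Soc.} 122 (1994), 117--129.
\bibitem{BAA} S. I. Betel\'u, D. G. Aronson and S. B. Angenent, Renormalization study of two-dimensional convergent solutions of the porous medium equation, \emph{Phys. D} 138 (2000), 344--359; arXiv:patt-sol/9908006.
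\bibitem{C} L. A. Caffarelli, The obstacle problem revisited, \emph{J. Fourier Anal. Appl.} 4 (1998), 383--402.
\bibitem{CVW} L. A. Caffarelli, J. L. V\'azquez and N. I. Wolanski, Lipschitz continuity of solutions and interfaces of the $N$-dimensional porous medium equation, \emph{Indiana Univ. Math. J.} 36 (1987), 373--401.
\bibitem{CW} L. A. Caffarelli and N. I. Wolanski, $C^{1,\alpha}$ regularity of the free boundary for the $N$-dimensional porous media equation, \emph{Comm. Pure Appl. Math.} 43 (1990), 885--902.
\bibitem{DM} J. Denzler and R. J. McCann, Nonlinear diffusion from a delocalized source: affine self-similarity, time reversal, \& nonradial focusing geometries, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 25 (2008), 865--888.
\bibitem{DS} D. De Silva and O. Savin, A short proof of boundary Harnack principle, \emph{J. Differential Equations} 269 (2020), 2419--2429.
\bibitem{DF} E. DiBenedetto and A. Friedman, H\"older estimates for nonlinear degenerate parabolic systems, \emph{J. Reine Angew. Math.} 357 (1985), 1--22.
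\bibitem{Diez} J. Diez, L. P. Thomas, S. Betel\'u, R. Gratton, B. Marino, J. Gratton, D. G. Aronson and S. B. Angenent, Noncircular converging flows in viscous gravity currents, \emph{Phys. Rev. E} 58 (1998), 6182.
\bibitem{He} Q. He, Porous medium type reaction-diffusion equation: large time behaviors and regularity of free boundary, arXiv preprint, 2024.
\bibitem{KKV} C. Kienzler, H. Koch and J. L. V\'azquez, Flatness implies smoothness for solutions of the porous medium equation, \emph{Calc. Var. Partial Differential Equations} 57 (2018), Paper No. 18.
\bibitem{LWZ} J. Liu, J. Wang and M. Zhou, Free boundary regularity for the porous medium equation, arXiv:2610.25740, 2026.
\bibitem{V} J. L. V\'azquez, \emph{The Porous Medium Equation: Mathematical Theory}, Oxford University Press, 2007.
\end{thebibliography}

\end{document}
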